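\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\nd{\operatorname{nd}}
\def\ecc{\operatorname{ecc}}

\begin{document}
\title[Complete Calabi-Yau metrics]{On the existence of complete Calabi-Yau metrics on complements of singular anticanonical divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The basic existence theorem for noncompact Calabi-Yau manifolds is due to Tian and Yau \cite{TY}:
{\it the complement of a smooth anticanonical divisor in a Fano manifold carries a complete Ricci-flat K\"ahler metric}.
Its proof corrects an explicit model at infinity, the Calabi ansatz. Donaldson \cite{Do} predicted that these metrics are limits of conic K\"ahler-Einstein metrics whose angle tends to zero, and this was confirmed in \cite{BG}.

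We fix the setting. Let $M$ be a Fano manifold of dimension $n$, and let $D=D_1+\dots+D_k\in|-K_M|$ be a reduced divisor with irreducible components $D_i$. The affine manifold $U=M\setminus D$ has a holomorphic volume form $\Omega$ with simple poles along $D$. Put $\mu=(\sqrt{-1})^{n^2}\Omega\wedge\bar\Omega$.

\begin{defi}
A complete Calabi-Yau metric on $U$ is a complete K\"ahler metric $\omega$ with $\omega^n=\mu$.
\end{defi}

Suppose that $D$ has simple normal crossings. For positive angles, Tian and Wang \cite{TW} proved that a log K-polystable log Fano pair $(M,\sum(1-\beta_i)D_i)$ has a conic K\"ahler-Einstein metric. The corresponding question for angle zero is known as the Tian-Yau problem: when does $U$ have a complete Calabi-Yau metric?

Collins and Li \cite{CL} constructed one when $k=2$, $n\ge3$ and $D_1,D_2$ are multiples of a single ample class. They proposed an inductive program for any number $k<n$ of ample components; see also \cite[Section 1]{CTY}. The program starts from a homogeneous solution of a real Monge-Amp\`ere equation. Such solutions were found in \cite{CTY} for proportional components, and in \cite{CFT} for more general pairs of convex cones. One then has to complete the resulting ansatz along every stratum of $D$. A model is also missing when $D$ is irreducible but singular; see \cite{So} for a recent construction related to ADE singularities of K3 surfaces.

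We give a construction which needs no model at infinity. The components may be non-proportional, non-ample and singular. What they must satisfy is a slope inequality. Write $D_I=\sum_{i\in I}D_i$, and let $\nd$ denote the numerical dimension of a nef divisor.

\begin{defi}
We call $D$ slope semistable if every $D_i$ is nef and
$$\frac{\nd(D_I)}{|I|}\,\ge\,\frac nk\qquad\text{for all nonempty } I\subset\{1,\dots,k\}.$$
\end{defi}

Recall that $(M,D)$ is dlt if every divisor over $M$ whose center lies in the locus where $D$ fails to have simple normal crossings has discrepancy greater than $-1$. Let $\tau=-\log|s_D|^2$, where $s_D$ is a defining section. Our main result is as follows.

\begin{theo}\label{main}
Assume that $(M,D)$ is dlt, $k<n$ and $D$ is slope semistable. Then $U$ has a complete Calabi-Yau metric $\omega=\sqrt{-1}\partial\bar\partial\varphi$. Moreover, at infinity,
$$\varphi=\tau^{\frac{n+k}{n}+o(1)},\qquad {\rm vol}\,B_r(q,\omega)=r^{\frac{2nk}{n+k}+o(1)}\quad(q\in U\text{ fixed}).$$
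\end{theo}

The slope inequality is automatic for nef and big components. In particular, we obtain the existence statement at which the program of Collins and Li aims.

\begin{cor}
If $D$ has simple normal crossings and $k<n$ ample components, then $U$ has a complete Calabi-Yau metric.
\end{cor}

By \cite{Fu}, ample components with $k\ge n$ occur only on projective spaces and quadrics. The case $k=1$ of Theorem \ref{main}, together with inversion of adjunction, extends the Tian-Yau theorem to singular divisors.

\begin{cor}
If $n\ge 2$ and $D\in|-K_M|$ is normal with canonical singularities, then $U$ has a complete Calabi-Yau metric.
\end{cor}

An example with a component that is not big is a general pair of divisors of bidegrees $(1,0)$ and $(2,3)$ in $\mathbb{CP}^2\times\mathbb{CP}^2$. We do not treat $k\geq n$, and we make no claim about uniqueness or curvature decay. Semistability is not necessary for existence alone, as a product of two Tian-Yau spaces of different dimensions shows.

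Here is the plan of the proof. In Section 2 we solve Monge-Amp\`ere equations on $M$ which agree with the Calabi-Yau equation on large regions of $U$. The solutions are smoothed conic metrics of nonnegative Ricci curvature, in the spirit of \cite{Ti15} and \cite{TW}. A gradient estimate reduces the theorem to a $C^0$-estimate at all scales. In Section 3 we attach to a potential a convex function on $\RR^k_+$ and a substitute for its Legendre transform. In Section 4 we combine them into an almost monotone quantity. This step is inspired by the monotonicity formula of Collins and Tong \cite{CT} for optimal transport between convex domains. Our quantity is a different one, which can be controlled directly from the complex equation. It gives the $C^0$-estimate provided that one sublevel set has its barycenter on a certain ray. In Section 5 we arrange this by a degree argument and pass to the limit.

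\section{Smoothed conic metrics of nonnegative Ricci curvature}
From now on $(M,D)$ is as in Theorem \ref{main}. We write $dd^c=\sqrt{-1}\partial\bar\partial$ and
$$\alpha=1+\frac kn,\qquad |x|=x_1+\dots+x_k\quad\text{for }x\in\RR_+^k=[0,\infty)^k.$$
For a subset of $\RR^k$, $|\cdot|$ is its Lebesgue measure. Positive constants $c,C$ depend only on $(M,D)$ and the background choices made below. We use \cite{GZ} for standard pluripotential theory.

By the basepoint-free theorem, each $D_i$ is semi-ample. Let $s_i$ be a defining section, and give $\mathcal O(D_i)$ the Fubini-Study metric induced by a free multiple. We scale it so that $t_i=-\log|s_i|^2\ge0$. The form $\theta_i=dd^ct_i$ extends to a smooth semipositive form on $M$. Put $t=(t_1,\dots,t_k):U\to\RR_+^k$. We choose the metric defining $\tau$ so that $\tau\ge1$ and $\theta=dd^c\tau$ is a K\"ahler form on $M$. Then $\tau-|t|$ is bounded, and $e^{-\tau}\mu$ is a smooth volume form on $M$.

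\begin{lem}\label{strata}
{\rm (i)} Each $Z_I=\bigcap_{i\in I}D_i$ is nonempty and irreducible of codimension $|I|$.

{\rm (ii)} On the smooth part of $Z=D_1\cap\dots\cap D_k$, no $\theta_j$ restricts to zero.

{\rm (iii)} For $y_i>0$, we have $(\sum y_iD_i)^n\ge c\,(y_1\cdots y_k)^{n/k}$.
\end{lem}
\begin{proof}
By Kawamata-Viehweg vanishing, $H^j(M,\mathcal O(-L))=0$ for $L$ nef and $j<\nd(L)$. Since $k<n$, we have $\nd(D_I)\ge|I|+1$ for $I\neq\emptyset$.

For a dlt pair, the components of $Z_I$ are log canonical centers of codimension $|I|$, an intersection of such centers is a union of such centers, and $D$ has simple normal crossings at the general point of each center \cite[Section 4.2]{Ko}. Hence the components of $Z_I$ are disjoint. The Koszul resolution and the vanishing give $H^0(\mathcal O_{Z_I})=\CC$. This proves (i).

If (ii) failed, some section $s_0$ of a multiple of $D_j$ would have no zero on $Z$. The Koszul complex of $s_0,\dots,s_k$ would be exact. Its $l$-th term is a sum of bundles $\mathcal O(-L)$ with $\nd(L)\ge l$, so we would get $H^0(\mathcal O_M)=0$.

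For (iii), assume $y_1\ge\dots\ge y_k$. Put $n_0=0$ and $n_j=\nd(D_1+\dots+D_j)\ge nj/k$. The form $\theta_1+\dots+\theta_j$ has rank $n_j$ on a Zariski open set. So on a fixed small ball, $\sum y_i\theta_i$ has at least $n_j$ eigenvalues greater than $cy_j$, for each $j$. Therefore
$$\Big(\sum y_iD_i\Big)^n\ge c\prod_jy_j^{n_j-n_{j-1}}=c\,y_k^n\prod_{j<k}\Big(\frac{y_j}{y_{j+1}}\Big)^{n_j}\ge c\prod_jy_j^{n/k}.\qedhere$$
\end{proof}

Take a log resolution $\pi:Y\to M$ which is an isomorphism over the simple normal crossing locus. Let $\tilde D_i$ be the strict transforms. By the dlt condition, $\pi^*\Omega$ has poles only along the $\tilde D_i$. Also $\tilde Z_I=\bigcap_{i\in I}\tilde D_i$ is the strict transform of $Z_I$, hence connected. Put $\sigma=1-\sum_E\log|s_E|^2$, where $E$ runs over the exceptional divisors and $|s_E|\le1$.

Fix finitely many charts on $Y$, with coordinates $z$ defined near the closed polydisc of radius $10$, whose open unit polydiscs cover $Y$. We require that each component of $\pi^{-1}(D)$ which meets a chart is a coordinate hyperplane there. In a given chart, let $J$ be the set of $i$ such that $\tilde D_i$ meets it, and label the coordinates so that $\tilde D_i=\{z_i=0\}$. Write $z_i=\exp(-x_i/2+\sqrt{-1}\vartheta_i)$ for $i\in J$, and let $z'$ denote the other coordinates. On the unit polydisc,
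\begin{equation}\label{local}
\mu=h(z)\,dx_J\,d\vartheta_J\,dV(z'),\qquad t=(x_J,0)+O(\sigma).
\end{equation}
Here $h\ge0$ is smooth, and $\sigma\le C(1+\sum_j|\log|z'_j||)$.

Among these charts we include one centered at a general point of $Z$, over which $\pi$ is an isomorphism. We call it the main chart, and in it we set
$$T_x=\{|z_i|^2=e^{-x_i}\text{ for }i\le k,\ |z_j|\le1\text{ for }j>k\},\qquad x\in\RR_+^k.$$
On $T_x$ we have $t=x+O(1)$. The next lemma is a quantitative form of a computation in \cite{BJ}. It holds after multiplying $\Omega$ by a constant, which we do once and for all.

\begin{lem}\label{equi}
There is a probability measure $\mu_Z$ with support $Z$ and the following property. Let $f\in C^\infty(M)$, $S\ge1$, let $K\subset\{x\in\RR^k_+:|x|\le S\}$ be convex, and let $g$ be Lipschitz on $K$. Then
$$\Big|\int_{t\in K}f\,g(t)\,d\mu-\int_Zf\,d\mu_Z\int_Kg\,dx\Big|\le C_f\,S^{k-1}\big(\sup|g|+S\,{\rm Lip}(g)\big).$$
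\end{lem}
\begin{proof}
Use a partition of unity and \eqref{local}. A chart with $|J|<k$ contributes $O(S^{k-1}\sup|g|)$. In a chart with $|J|=k$, the smooth factors differ from their values at $z_J=0$ by $O(\sum e^{-x_i/2})$, which gives an error of the same size. It remains to replace $t$ by $x_J$. For fixed $z'$ they differ by at most $\ell=C(1+\sum|\log|z'_j||)$. The $\ell$-neighborhood of $\partial K$ has volume at most $C\ell(S+\ell)^{k-1}$, and all powers of $\ell$ are integrable in $z'$. The lemma follows, with $\mu_Z$ the measure defined by the residue of $\Omega$.
\end{proof}

We now define the approximating metrics. Let $R$ be large. For $y\in(0,\infty)^k$ with $k!\,y_1\cdots y_k=R^{-k}$, put
$$\Sigma=\{x\in\RR_+^k:y\cdot x\le1\},\qquad \ecc(y)=\max_i\max\{Ry_i,(Ry_i)^{-1}\}.$$
Thus $|\Sigma|=R^k$. We only consider $y$ in the set $\mathcal Y_R$ defined by $\ecc(y)\le R^\epsilon$, where $\epsilon=\epsilon(n)>0$ is small.

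Let $\widetilde{\max}\ge\max$ be a regularized maximum. It is smooth, convex and nondecreasing, and it equals the largest entry when that entry exceeds the others by at least $1$. Set
$$\chi_y=\widetilde{\max}\Big\{0,\ \frac{y\cdot t-1}{2|y|}-1,\ \tau-2R\ecc(y)\Big\},\qquad\nu=e^{-\chi_y}\mu.$$
Without the third entry, $\nu$ would be a conic volume form for the log Fano pair $(M,\sum(1-\beta_i)D_i)$ with $\beta=y/(2|y|)$. The third entry makes it a smooth volume form on $M$. We have $\nu\le\mu$, with equality on $\{t\in\Sigma\}$.

Apply Lemma \ref{equi} to slabs of bounded width parallel to $\{y\cdot x=1\}$, and to shells $\{j\le|x|\le j+1\}$. Summing the geometric series gives
\begin{equation}\label{mass}
\nu\{|t|\le S,\ t\notin\Sigma\}\le CS^{k-1}\quad(S\geq 1),\qquad \tfrac34R^k\le\nu(U)\le2R^k.
\end{equation}

Define $A>0$ by $A^n\int_M(\sum y_i\theta_i)^n=\nu(U)$. By Lemma \ref{strata}(iii),
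\begin{equation}\label{A}
c\,\ecc(y)^{-1}R^\alpha\le A\le CR^\alpha.
\end{equation}
The class of $\sum y_i\theta_i$ is K\"ahler. By Yau's theorem \cite{Ya}, there is a unique function $\varphi=\varphi_y$ on $U$ such that $\varphi-Ay\cdot t$ is smooth on $M$, the form $\omega=dd^c\varphi$ is K\"ahler on $M$, and
$$(dd^c\varphi)^n=\nu,\qquad\max_{T_0}\varphi=0.$$
We have ${\rm Ric}(\omega)=dd^c\chi_y\ge0$. By the implicit function theorem, $\varphi_y-Ay\cdot t\in C^0(M)$ depends continuously on $y$. We write $\hat\varphi=\varphi-\min\varphi$.

\begin{lem}\label{gradient}
Put $\kappa=2/(A\min_iy_i)$. Then $|\partial\varphi|_\omega^2\le(n+2)\,\hat\varphi\,e^{\kappa\hat\varphi}$ on $U$.
\end{lem}
\begin{proof}
Put $P=|\partial\varphi|_\omega^2$. In normal coordinates $\varphi_{i\bar j}=\delta_{ij}$, so $P_i=\varphi_{ij}\varphi_{\bar j}+\varphi_i$. The Bochner formula gives $\Delta P\ge|\varphi_{ij}|^2\ge|\partial P-\partial\varphi|^2/P$ where $P>0$. Hence
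$$\Delta\log P\ge-\frac2P\,{\rm Re}\langle\partial\log P,\partial\varphi\rangle.$$
Let $f(s)=-\kappa s-\log(s+\eta)$ with $\eta>0$. Since $\omega$ is smooth on $M$, we have $P=O(e^\tau)$, so $Pe^{f(\hat\varphi)}$ tends to $0$ along $D$. At its maximum, $\partial\log P=-f'\partial\varphi$ and $0\ge(n+2)f'+f''P$. The maximum is therefore at most
$$\sup_{s\ge0}\,(n+2)(1+\kappa s+\kappa\eta)e^{-\kappa s}=(n+2)(1+\kappa\eta).$$
Now let $\eta\to0$.
\end{proof}

The next lemma is Ko\l odziej's argument \cite{Kol}, with the dependence on the density made explicit. We use the uniform estimate
\begin{equation}\label{skoda}
\int_Me^{-c(V-\sup V)}e^{-\tau}d\mu\le C\qquad\text{for all $\theta$-psh }V.
\end{equation}

\begin{lem}\label{well}
Let $B,S\ge1$ and $b\in\RR$. Assume that $W=\{\varphi<B\tau-b\}$ is relatively compact in $U$, that $\nu(W)\le\frac12$, and that $\nu\le e^{S-\tau}\mu$ on $W$. Then $\varphi\ge B\tau-b-CS$ on $U$.
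\end{lem}
\begin{proof}
Put $W_s=\{\varphi<B\tau-b-s\}$ and $l_j=\min\{s\ge0:\nu(W_s)\le2^{-j}\}$, so that $l_1=0$. If $l_j<s<l_{j+1}$, choose a compact $K\subset W_s$ with $\nu(K)>2^{-j-1}$. Let $V\ge0$ be its regularized $\theta$-extremal function. Then $V=0$ almost everywhere on $K$, and $(\theta+dd^cV)^n$ is carried by $K$ and has mass at least $1$. By \eqref{skoda}, $\sup V\le N:=C(S+j)$.

Put $\eta=\min\{1,(s-l_j)/N\}$ and $g=B\tau-b-s+\eta V$. Then $dd^cg\ge\eta(\theta+dd^cV)$ and $K\subset\{\varphi<g\}\subset W_{l_j}$. The comparison principle gives $\eta^n\le2^{-j}$. Thus $l_{j+1}-l_j\le C(S+j)2^{-j/n}$. Summing over $j$, we find that the open set $W_{CS}$ has measure zero, so it is empty.
\end{proof}

\begin{lem}\label{top}
On $U$ we have
$$c\,\ecc(y)^{-2}R^{\alpha-1}\tau-C\ecc(y)^2R^\alpha\le\varphi\le C\ecc(y)R^{\alpha-1}\tau.$$
\end{lem}
\begin{proof}
Put $v=\varphi-Ay\cdot t$ and $B_1=C\ecc(y)R^{\alpha-1}$. By \eqref{A}, $v/B_1$ is $\theta$-psh. Since $T_0$ is not pluripolar, the normalization gives $|\sup v|\le CB_1$. This proves the upper bound.

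Take $B=\frac12A\min y_i$ and $S=2R\ecc(y)$. Then $\varphi\ge2B\tau+v-CB$ and $\nu\le e^{S-\tau}\mu$ on $U$. By \eqref{skoda}, Lemma \ref{well} applies with $b=CB_1S$ for a large $C$. This gives the lower bound.
\end{proof}

\section{Basic estimates for plurisubharmonic functions}
For a locally bounded psh function $v$ on $U$, the function
$$v^\flat(x)=\max_{T_x}v$$
is convex on $\RR_+^k$. We first show that it determines $v$ up to a small error. Related estimates appear in \cite{BFJ} in the non-Archimedean setting, and in \cite{Li} for degenerating Calabi-Yau manifolds.

\begin{lem}\label{conc}
Let $S\ge C$, and let $v$ be psh on $U$ with $|v|\le H$ on $\{\tau\le4S\}$. Then $v^\flat$ is $CH/S$-Lipschitz on $\{|x|\le S\}$, and
\begin{equation}\label{upper}
v\le v^\flat(t)+C\sigma H/S\qquad\text{on }\{|t|\le S\}.
\end{equation}
Moreover, for $L\ge1$, we have $\sigma\le L$ and $v\ge v^\flat(t)-CLH/S$ on $\{|t|\le S\}$, outside a set of $\mu$-measure at most $CS^ke^{-cL}$.
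\end{lem}
\begin{proof}
Put $g=(H/S)(\frac32\tau-4S)$. Replace $v$ by $\max\{v,g\}$ on $\{\tau\le4S\}$ and by $g$ elsewhere. This does not change $v$ on $\{\tau\le2S\}$. After dividing by $3H/(2S)$, it suffices to treat $v=\tau+V$, with $V$ a bounded $\theta$-psh function on $M$ and with $H/S$ replaced by $1$.

In each chart, let $f$ be the sum of $V$ and a fixed smooth potential of $\pi^*\theta$. Put $\tilde t_i=-\log|s_{\tilde D_i}|^2\ge0$. For $I\subset J$ and $x\in\RR_+^I$, define
\begin{align*}
f_I(x)&=\max\{f:|z_i|^2\le e^{-x_i}\text{ for }i\in I,\ |z_j|\le1\text{ for }j\notin I\},\\
N_I(x)&=\max\{V(q):q\in Y,\ \tilde t_i(q)\ge x_i\text{ for }i\in I\}.
\end{align*}
We claim that {\it in every chart with $J\supset I$, the function $f_I$ is $C$-Lipschitz and $|f_I-N_I|\le C$.} We use induction on $|I|$.

Let $i\in I$ and $I'=I\setminus\{i\}$. As a function of $x_i\ge-1$, $f_I$ is convex and nonincreasing. It equals $f_{I'}$ at $x_i=0$, and by induction it is at most $f_{I'}+C$ at $x_i=-1$. Hence $f_I$ is $C$-Lipschitz on $\RR_+^I$. Since $\tilde t_i=x_i+O(1)$ in the chart, it follows that $f_I\le N_I+C$.

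Conversely, $N_I(x)\le f_I(x)+C$ in at least one chart. Indeed, if all $x_i$ exceed a large constant, then the set defining $N_I(x)$ is covered by the unit polydiscs of charts with $J\supset I$. If some $x_i$ is below that constant, then $N_I\le N_{I'}\le f_{I'}+C\le f_I+C'$. In particular, $N_I$ is Lipschitz up to a bounded error.

We must propagate the last inequality to the other charts, and may assume that all $x_i$ are large. The maximum of $f$ over $\{|z_i|^2\le e^{-x_i},\ i\in I\}$ is a psh function of the remaining coordinates. It is at most $N_I(x)+C$ on the polydisc of radius $10$. Suppose that its maximum on the unit polydisc is at least $N_I(x)-C$. By compactness of psh functions, its supremum on any fixed open subset is then at least $N_I(x)-C'$. So the inequality passes to every chart which overlaps the given one along $\tilde Z_I$. As $\tilde Z_I$ is connected, the claim follows. The same argument, with $\tilde Z_\emptyset=Y$, starts the induction.

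In the main chart we may take $f=v+\sum_{i\le k}\log|z_i|^2$. Then $v^\flat(x)=f_{\{1,\dots,k\}}(x)+|x|$, so $v^\flat$ is Lipschitz. In any chart, the claim gives $f_J(x_J)+|x_J|=v^\flat(x_J,0)+O(1)$. Together with \eqref{local}, this proves \eqref{upper}.

Finally, fix $x\in\RR_+^J$ and use the coordinates $(e^{x_i/2}z_i,z')$. On a fixed polydisc of radius $2$, the function $f-f_J(x)$ is psh and at most $C$. Its maximum on the unit polydisc is $0$. So $e^{-c(f-f_J(x))}$ has bounded integral there, by H\"ormander's uniform integrability theorem. The part of the chart where $|t|\le S$ is covered by $CS^k$ regions in which $x_J$ varies in a unit cube. On each of them $\mu$ is dominated by Lebesgue measure in the rescaled coordinates, and $e^{c\sigma}$ has bounded integral. Chebyshev's inequality gives the last assertion.
\end{proof}

Next we construct the substitute for the Legendre transform. General sections of a multiple of $D$ give a finite map $p:U\to\CC^n$ with $\log(1+|p|^2)=c_0\tau+O(1)$ for some $c_0>0$. If $v$ is psh on $U$, its maximum over the fibers of $p$ is psh on $\CC^n$. Hence
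\begin{equation}\label{three}
s\mapsto\max\{v:\log|p|^2\le s\}\quad\text{is convex.}
\end{equation}

Fix a compact domain $U_0\subset U$ with smooth boundary which contains $T_0$ and $\{|p|\le1\}$. For $\lambda\in\RR$, let $P_\lambda$ be the largest psh function on $U$ such that
$$P_\lambda\le\varphi\ \text{ on }U,\qquad P_\lambda\le-\lambda\ \text{ on }U_0.$$
We have $P_\lambda=\varphi$ for $\lambda\le-\max_{U_0}\varphi$, and $0\le P_\lambda-P_{\lambda'}\le\lambda'-\lambda$ for $\lambda\le\lambda'$. Define
$$w(q)=\sup\{\lambda:P_\lambda(q)=\varphi(q)\}.$$
It is finite by \eqref{three}, and $\{w<\lambda\}=\{P_\lambda<\varphi\}$. Envelopes and contact sets are used in a similar way in \cite{RW}.

\begin{lem}\label{energy}
For every $\lambda$,
$$\int_{w<\lambda}(\varphi+w)\,d\nu\le n\int_U(\lambda-w)_+\,d\nu.$$
\end{lem}
\begin{proof}
Put $P=P_\lambda$. Since $\varphi-P$ is bounded, $dd^cP$ extends to a positive current $\omega_P$ on $M$ with bounded potentials, in the class of $\omega$. A quasi-psh function lying below a smooth function has the same Monge-Amp\`ere measure as that function on their contact set \cite{DT}. By balayage, $\omega_P^n$ vanishes on $\{P<\varphi\}\setminus U_0$. Hence
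\begin{equation}\label{decomp}
\omega_P^n=1_{\{w\ge\lambda\}}\nu+\gamma_\lambda,
\end{equation}
where $\gamma_\lambda$ is a positive measure on $U_0$ of mass $\nu\{w<\lambda\}$.

Consider the energy
$$E(\lambda)=\frac1{n+1}\sum_{j=0}^n\int_M(\varphi-P_\lambda)\,\omega^j\wedge\omega_{P_\lambda}^{n-j}.$$
For $\lambda<\lambda'$, the concavity of the Monge-Amp\`ere energy and \eqref{decomp} give
$$E(\lambda')-E(\lambda)\le\int_M(P_\lambda-P_{\lambda'})\,\omega_{P_{\lambda'}}^n\le(\lambda'-\lambda)\,\nu\{w<\lambda'\}.$$
Therefore $E(\lambda)\le\int(\lambda-w)_+d\nu$.

For $N\in\RR$, put $f=\min\{P,N\}+\lambda$. This is a difference of bounded quasi-psh functions on $M$, and $dd^cf=\omega_P-\omega_{\max\{P,N\}}\le\omega_P$. Since $f\le0$ on $U_0$, \eqref{decomp} and integration by parts give
$$\int_{w<\lambda}f\,d\nu\le\int_Mf\,(\omega^n-\omega_P^n)\le\sum_{j=0}^{n-1}\int_M(\varphi-P)\,\omega^j\wedge\omega_P^{n-j}.$$
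Let $N\to\infty$ and add $\int(\varphi-P)\,d\nu$ to both sides. We obtain
$$\int_{w<\lambda}(\varphi+\lambda)\,d\nu\le(n+1)E(\lambda)\le(n+1)\int(\lambda-w)_+d\nu,$$
which is the assertion.
\end{proof}

\section{Monotonicity and the $C^0$-estimate}
Put $u=\varphi^\flat$, so that $u(0)=0$. Since $\varphi$ is strictly psh, $u$ is strictly convex. For $0<m\le R^k/2$, define $a(m)$ and $K_m$ by
$$K_m=\{x\in\Sigma:u(x)\le a(m)\},\qquad|K_m|=m.$$

Let $G=\bigwedge_{i=1}^k\sqrt{-1}\,\partial t_i\wedge\bar\partial t_i$. Since $s_i\,\partial t_i$ is smooth on $M$, we can write
$$\theta_j\wedge G\wedge\theta^{n-k-1}=f_j\,\mu,\qquad 0\le f_j\in C^\infty(M).$$
By Lemma \ref{strata}(ii), the numbers $\xi_j=\int_Zf_j\,d\mu_Z$ are positive. Put $\xi=(\xi_1,\dots,\xi_k)$.

\begin{defi}
Let $r_0\le R/16$. The pair $(y,r_0)$ is balanced if the barycenter of $K_{r_0^k}$ is a multiple of $\xi$. It is $\epsilon$-controlled if $\ecc(y)\le R^\epsilon$ and
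\begin{align}
\varphi&\le r^{\alpha+\epsilon}&&\text{on }\{\tau\le r\},\text{ for }r\ge r_0,\label{H1}\\
\varphi&\ge r^{\alpha-1-\epsilon}\tau-r^{\alpha+\epsilon}&&\text{on }U,\text{ for }r_0\le r\le R.\label{H2}
\end{align}
\end{defi}

Put $\Lambda(r)=\exp((\log r)^{3/4})$. The goal of this section is the following self-improving estimate.

\begin{prop}\label{C0}
There are $\epsilon>0$, $r_*$ and $C$ with the following property. If $r_*\le r_0\le R/16$ and $(y,r_0)$ is balanced and $\epsilon$-controlled, then $\ecc(y)\le\Lambda(R)^C$ and
\begin{align}
\varphi&\le\Lambda(r)^Cr^\alpha&&\text{on }\{\tau\le r\},\text{ for }r\ge r_0,\label{C1}\\
\varphi&\ge\Lambda(r)^{-C}r^{\alpha-1}\tau-\Lambda(r)^Cr^\alpha&&\text{on }U,\text{ for }r_0\le r\le R.\label{C2}
\end{align}
In particular, $(y,r_0)$ is $\epsilon/2$-controlled.
\end{prop}

We assume the hypotheses of this proposition for the rest of the section. Put $m_0=r_0^k$ and $\delta=1/(2k+6)$. At a scale $r\in[r_0,R]$, we write $O^*(f)$ for a quantity bounded in absolute value by $r^{C(n)\epsilon}f$. Only finitely many exponents $C(n)$ occur. We choose $\epsilon$ so that each $C(n)\epsilon$ is less than $\delta/2$ and $1/(2n)$, and then we take $r_*$ large. The constants $c,C$ do not depend on $r_*,r_0,r,R$ or $y$.

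Let $b(m)=\inf\{\lambda:\nu\{w\le\lambda\}\ge m\}$. We collect the direct consequences of being controlled. Let $S=O^*(r)$.

\smallskip\noindent
(a) We have $\varphi=O^*(r^\alpha)$ on $\{|t|\le S\}$, and $u$ is $O^*(r^{\alpha-1})$-Lipschitz on $\{|x|\le S\}$. On $\{|t|\le S\}$, outside an exceptional set of $\mu$-measure at most $r^{-10}$,
$$\sigma\le r^\epsilon,\qquad\varphi=u(t)+O^*(r^{\alpha-1}).$$
This is Lemma \ref{conc} with $L=r^\epsilon$.

\smallskip\noindent
(b) By \eqref{H2}, $\tau=O^*(r)$ wherever $\varphi\le O^*(r^\alpha)$, and $|x|=O^*(r)$ wherever $u(x)\le O^*(r^\alpha)$.

\smallskip\noindent
(c) By \eqref{upper} at scale $r_0$, we have $w\ge-\max_{U_0}\varphi\ge-r_0^{\alpha-\delta}$. Applying \eqref{three} to $P_\lambda$ shows that $w=O^*(r^\alpha)$ on $\{|t|\le S\}$.

\smallskip\noindent
(d) Let $m=r^k\le R^k/2$. For some $S=O^*(r)$, the set $\Sigma\cap\{|x|\le S\}$ has volume at least $2m$. To see this, use a standard simplex if $r\le\sqrt R$, and a dilate of $\Sigma$ otherwise. By Lemma \ref{equi}, $\nu\{|t|\le S\}\ge m$. Hence $a(s)$ and $b(s)$ are $O^*(r^\alpha)$ for $s\le m$, and $|x|=O^*(r)$ on $K_m$.

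\smallskip
Now we introduce the almost monotone quantity. {\it In what follows, $m$ and $r$ are always related by $m=r^k$.} Set
$$\cA(m)=\int_0^ma=\int_{K_m}u\,dx,\qquad\cB(m)=\int_0^mb=m\,b(m)-\int(b(m)-w)_+d\nu,$$
$$F=\cA+\cB,\qquad\Theta(m)=\frac{F(m)}{r^{k+\alpha}},$$
$$d_1=k(ma-\cA)-F,\qquad d_2=n(mb-\cB)-F.$$
Since $\alpha/k=1/k+1/n$, we have almost everywhere
\begin{equation}\label{derivative}
m\,\Theta'(m)=r^{-k-\alpha}\Big(\frac{d_1}k+\frac{d_2}n\Big).
\end{equation}
We also put $u^*=x\cdot\nabla u-u$. It is defined almost everywhere, and it is nonnegative because $u(0)=0$. Integration by parts along the rays of $\Sigma$ gives
\begin{equation}\label{poho}
\int_{K_m}|x|^j\,x\cdot\nabla u\,dx\le(k+j)\int_{K_m}|x|^j(a(m)-u)\,dx,\qquad j=0,1.
\end{equation}
The case $j=0$ says that
\begin{equation}\label{d1}
\int_{K_m}u^*dx\le\cB(m)+d_1(m).
\end{equation}

\begin{lem}\label{mono}
Let $m_0\le m\le R^k/2$. For every measurable $E\subset K_m$,
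\begin{equation}\label{E}
\cB(|E|)\le\int_Eu^*dx+r^{k+\alpha-\delta}.
\end{equation}
Moreover, $d_1(m),d_2(m)\ge-r^{k+\alpha-\delta}$ and $\Theta(m)\le C$.
\end{lem}
\begin{proof}
Put $\eta=r^{-1/2}$ and
$$u^*_\eta(x)=\frac{u((1+\eta)x)-(1+\eta)u(x)}\eta.$$
By convexity, $u^*(x)\le u^*_\eta(x)\le u^*((1+\eta)x)$. Integrating over a simplex $\{|x|\le O^*(r)\}$ which contains $K_m$, we get
$$\int_{K_m}(u_\eta^*-u^*)\,dx=O^*(r^{k+\alpha-1/2}).$$

Let $q$ be a non-exceptional point with $x=t(q)\in K_m$, and put $\lambda=w(q)$. The function $P_\lambda^\flat$ is convex and at most $u$, and $P_\lambda^\flat(0)\le-\lambda$. By (a), (c) and \eqref{upper} applied to $P_\lambda$,
$$u(x)-O^*(r^{\alpha-1})\le\varphi(q)=P_\lambda(q)\le\frac{u((1+\eta)x)-\eta\lambda}{1+\eta}+O^*(r^{\alpha-1}).$$
That is, $w(q)\le u^*_\eta(t(q))+O^*(r^{\alpha-1/2})$. The function $u^*_\eta$ is $O^*(r^{\alpha-1/2})$-Lipschitz on $K_m$. So for $\lambda=b(|E|)$, Lemma \ref{equi} gives
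\begin{align*}
\int_E(\lambda-u^*)\,dx&\le\int_{K_m}(\lambda-u^*_\eta)_+dx+O^*(r^{k+\alpha-1/2})\\
&\le\int_U(\lambda-w)_+d\nu+O^*(r^{k+\alpha-1/2}).
\end{align*}
This proves \eqref{E}. The bound for $d_1$ follows from \eqref{d1}.

For $d_2$, write $a=a(m)$ and $b=b(m)$. Let $g$ be a convex combination of $1_{\{w<b\}}$ and $1_{\{w\le b\}}$ with $\int g\,d\nu=m$. Then $\int gw\,d\nu=\cB(m)$. Lemma \ref{energy}, used for $\lambda=b$ and for $\lambda\downarrow b$, gives
$$n(mb-\cB)-\cB\ge\int g\varphi\,d\nu\ge ma-\int(a-\varphi)_+d\nu.$$
By (a), (b), \eqref{mass} and Lemma \ref{equi}, the last integral equals
$$\int_{K_m}(a-u)\,dx+O^*(r^{k+\alpha-1})=ma-\cA+O^*(r^{k+\alpha-1}).$$
This is the bound for $d_2$.

Finally, $u-Ay\cdot x$ is bounded, so convexity gives $x\cdot\nabla u\le Ay\cdot x\le A$ on $\Sigma$. By \eqref{E}, $F(m)\le Am+r^{k+\alpha-\delta}$. Hence $\Theta(R^k/2)\le C$ by \eqref{A}. Integrating \eqref{derivative} from $m$ to $R^k/2$ gives $\Theta(m)\le C$.
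\end{proof}

The next lemma explains the role of $\xi$.

\begin{lem}\label{capacity}
Let $r\in[r_0,R]$ and $0<T=O^*(r)$.

{\rm (i)} We have $u(T\xi)\ge-r^{\alpha-\delta}$.

{\rm (ii)} Let $K\subset\Sigma\cap\{|x|\le O^*(r)\}$ be a convex body with $|K|\ge r^k$ which contains a translate of the segment $[0,T\xi]$. If $h\ge\max\{{\rm osc}_Ku,\,r^{\alpha-\delta}\}$, then
$$|K|^2\,T^{n-k}\le Ch^n.$$
\end{lem}
\begin{proof}
Let $r^{1/2}\le\ell\le r$. Let $\psi\ge0$ be smooth, supported in $\{\min x_i\ge r^{1/2},\ |x|\le O^*(r)\}$, with $|\nabla^j\psi|\le C\ell^{-j}$ for $j\le2$. Since $d(\psi(t))\wedge G=0$, a direct computation gives
$$dd^c(\psi(t)G)=-\sum_j\psi_j(t)\,\theta_j\wedge G+\psi(t)\,dd^cG.$$
Each term of $dd^cG$ lacks one factor $\partial t_i$ and one factor $\bar\partial t_j$. So $|dd^cG\wedge\theta^{n-k-1}|\le C\sum e^{-t_i}\mu$. Integrating by parts and using (a) and Lemma \ref{equi}, we obtain
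\begin{equation}\label{stokes}
0\le\int_U\psi(t)\,\omega\wedge G\wedge\theta^{n-k-1}=-\int u\;\xi\cdot\nabla\psi\,dx+O^*(r^{k+\alpha}\ell^{-2}).
\end{equation}

For (i), take $\psi^s(x)=\zeta((x-s\xi)/\ell)$, where $\zeta\geq 0$ is supported in $(1,2)^k$ and has integral $1$. Then \eqref{stokes} says that
$$\frac d{ds}\Big(\ell^{-k}\int u\,\psi^s\,dx\Big)\ge-O^*(r^{k+\alpha}\ell^{-k-2}).$$
Integrate over $[0,T]$ and use the Lipschitz bound for $u$. This gives
$$u(T\xi)-u(0)\ge-O^*(r^{k+1+\alpha}\ell^{-k-2}+r^{\alpha-1}\ell).$$
The choice $\ell=r^{1-2\delta}$ proves (i).

For (ii), let $\mathcal E$ be the John ellipsoid of $K$, with semi-axis vectors $e_1,\dots,e_k$. Their lengths are at least $r^{1-C(n)\epsilon}$. Choose $\psi$ supported in $\frac12\mathcal E$ and equal to $1$ on $\frac14\mathcal E$, by pulling back a fixed cut-off function. Then
$$|\partial_{e_j}^2\psi|\le C,\qquad|\xi\cdot\nabla\psi|\le C/T.$$
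We may subtract a constant from $u$ in \eqref{stokes}. Hence
\begin{equation}\label{horizontal}
\int_U\psi(t)\,\omega\wedge G\wedge\theta^{n-k-1}\le Ch|K|/T.
\end{equation}

In the unit polydisc of the main chart, $\mu$ is comparable to $dx\,d\vartheta\,dV(z')$. Put $V_j=\sum_i(e_j)_i\,z_i\partial_{z_i}$. Integration by parts in $x$ and $\vartheta$, together with (a), gives
\begin{equation}\label{vertical}
\int\psi(x)|V_j|_\omega^2\,dx\,d\vartheta\,dV=\int(\varphi-\min_Ku)\,\partial_{e_j}^2\psi\,dx\,d\vartheta\,dV\le Ch|K|.
\end{equation}

Consider the part of this polydisc where $x\in\frac18\mathcal E$. It has measure at least $c|K|$, and there $\psi(x)=\psi(t)=1$ and $\omega^n=\mu$. On it, the common kernel of the $\partial t_i$ has a basis
$$W_l=\partial_{z_l}+\sum_{i\le k}c_{il}\,z_i\partial_{z_i}\qquad(k<l\le n)$$
with bounded $c_{il}$, and $\omega\wedge G\wedge\theta^{n-k-1}\ge c\sum_l|W_l|_\omega^2\,\mu$. By \eqref{horizontal} and \eqref{vertical}, at some point of this region we have $|V_j|_\omega^2\le Ch$ and $|W_l|_\omega^2\le Ch/T$ for all $j,l$. The Gram determinant of the $V_j$ and $W_l$ is comparable to $|K|^2$, because $\omega^n=\mu$. Hadamard's inequality gives $|K|^2\le Ch^k(h/T)^{n-k}$.
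\end{proof}

\begin{lem}\label{pinch}
We have $K_{2m_0}\subset\{|x|\le Cr_0\}$. Moreover,
\begin{align}
|a(s)|+|b(s)|&\le Cr^\alpha&&\text{for }m_0\le m\le R^k/4\text{ and }0<s\le m,\label{ab}\\
a(m)&\ge cr^\alpha&&\text{for }2m_0\le m\le R^k/2,\label{alower}
\end{align}
and
\begin{equation}\label{total}
\int_{m_0}^{R^k/2}\frac{|d_1|+|d_2|}{r^{k+\alpha}}\,\frac{dm}m\le C.
\end{equation}
\end{lem}
\begin{proof}
Put $K=K_{m_0}$ and $h=a(m_0)-\min_\Sigma u$. Let $T\xi$ be the barycenter of $K$. By Jensen's inequality and Lemma \ref{capacity}(i),
\begin{equation}\label{jensen}
a(m_0)\ge\cA(m_0)/m_0\ge u(T\xi)\ge-r_0^{\alpha-\delta}.
\end{equation}
The function $a(m_0)-u$ is concave and nonnegative on $K$, so its average is at least $h/(k+1)$. Using $\cA(2m_0)\ge\cA(m_0)+m_0a(m_0)$ and (c), we get
\begin{equation}\label{Flower}
F(2m_0)\ge m_0\Big(\frac h{k+1}-4r_0^{\alpha-\delta}\Big).
\end{equation}
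By Lemma \ref{mono}, $h\le Cr_0^\alpha$. Since $\min_\Sigma u\le0$, \eqref{jensen} shows that $|u|\le Cr_0^\alpha$ on the convex hull of $K$ and $0$. Lemma \ref{capacity}(ii), applied to this hull, gives
$$r_0^{2k}\,T^{n-k}\le Cr_0^{n+k}.$$
As $k<n$, we conclude that $T\le Cr_0$.

The maximum of a nonnegative linear function on a convex body is at most $k+1$ times its average. So $K\subset\{|x|\le Cr_0\}$. Having volume $r_0^k$, the set $K$ therefore contains a ball of radius $cr_0$. The convex set $K_{2m_0}$ contains this ball and has volume $2r_0^k$, which gives the first assertion.

Next apply Lemma \ref{capacity}(ii) to $K$ itself, with $T=cr_0$. It gives $h\ge cr_0^\alpha$, and then $\Theta(2m_0)\ge c$ by \eqref{Flower}. By \eqref{derivative} and Lemma \ref{mono}, $\Theta(m)\ge c-Cr_0^{-\delta}\ge c/2$ for $m\ge2m_0$. Now $kma=d_1+F+k\cA$, and $\cA(m)/m$ is increasing. So \eqref{alower} follows from \eqref{jensen}.

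The functions $a$ and $b$ are nondecreasing and at least $-Cr_0^\alpha$. Hence $\Theta(2m)\le C$ implies \eqref{ab}. Finally $\Theta(m_0)\ge-C$, so \eqref{total} follows from \eqref{derivative} and Lemma \ref{mono}.
\end{proof}

The bound \eqref{total} says that $u$ is nearly homogeneous at most scales. Consequently, the shape of $K_m$ changes slowly.

\begin{lem}\label{drift}
For $2m_0\le m\le R^k/8$, we have $K_m\subset\{|x|\le r\Lambda(r)^C\}$. Also, $\ecc(y)\le\Lambda(R)^C$.
\end{lem}
\begin{proof}
Put
$$\rho(m)=\Big(\frac{r_0}r\Big)^\alpha+r^{-\delta}+r^{-\alpha}\int_{m_0}^{2m}\frac{|d_1(s)|+|d_2(s)|}{s^2}\,ds.$$
By \eqref{total}, $\rho\le C$ and $\sum_j\rho(2^jm_0)\le C$. Also $\rho(m')\le C\rho(m)$ for $m/2\le m'\le m$.

The function $V=\cB-(\alpha-1)\cA$ satisfies $(V/s)'=(d_2-d_1)/(ns^2)$. Together with \eqref{ab} at $m_0$, this gives
$$|V(s)|\le C\rho(m)\,r^{k+\alpha}\qquad(s\le m).$$
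The function $sa(s)-\cA(s)$ is nondecreasing, and $F$ is $Cr^\alpha$-Lipschitz on $[0,2m]$. So for $m_0\le s\le m$ and $0<\eta\le1$,
$$d_1(s)\le\frac1{\eta m}\int_s^{s+\eta m}|d_1|+C\eta\,r^{k+\alpha}\le C\Big(\frac{\rho(m)}\eta+\eta\Big)r^{k+\alpha}.$$
For $s\le m_0$ we have $d_1(s)\le Cr_0^{k+\alpha}$. Put $\Delta=C\rho(m)^{1/2}r^{k+\alpha}$. By \eqref{d1} and \eqref{E}, for $s\le m$ and $E\subset K_m$,
\begin{equation}\label{two}
\int_{K_s}u^*dx\le(\alpha-1)\cA(s)+\Delta,\qquad\int_Eu^*dx\ge(\alpha-1)\cA(|E|)-\Delta.
\end{equation}

Let $0\le\lambda\le a=a(m)$, and put $g(\lambda)=\int_\Sigma(\lambda-u)_+dx=\sup_s(\lambda s-\cA(s))$. The two inequalities in \eqref{two} give, respectively,
\begin{align*}
\int_{K_m\cap\{u\le\lambda\}}((\alpha-1)\lambda-u^*)\,dx&\ge(\alpha-1)g(\lambda)-\Delta,\\
\int_{K_m}((\alpha-1)\lambda-u^*)_+\,dx&\le(\alpha-1)g(\lambda)+\Delta.
\end{align*}
So the integral of $((\alpha-1)\lambda-u^*)_+$ over $K_m\cap\{u>\lambda\}$ is at most $2\Delta$. Integrate this over $\lambda\in[0,a]$, and recall that $u^*\ge0$. By \eqref{alower}, we obtain
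\begin{equation}\label{L2}
\int_{K_m}(\alpha u-x\cdot\nabla u)_+^2\,dx\le Ca\Delta\le C\rho(m)^{1/2}a^2m.
\end{equation}

Now put $X(\lambda)=\int_\Sigma(\lambda-u)_+|x|\,dx$, so that $X'(a)=\int_{K_m}|x|\,dx$. Since $u\le a/2$ on $\{x/2:x\in K_m\}$, we have
\begin{equation}\label{X}
aX'(a)\le2^{k+2}X(a),\qquad m\max_{K_m}|x|\le(k+1)X'(a).
\end{equation}
By \eqref{poho} with $j=1$, \eqref{L2} and \eqref{X},
$$\alpha\,(aX'-X)=\alpha\int_{K_m}u\,|x|\,dx\le(k+1)X+C\rho(m)^{1/4}X.$$
In other words,
$$\frac{d\log X}{d\log a}\le1+\frac{k+1}\alpha+C\rho(m)^{1/4}.$$

When $m$ doubles, $\log a$ increases by at most $C$. By H\"older's inequality, $\sum_{j\le N}\rho(2^jm_0)^{1/4}\le CN^{3/4}$. By Lemma \ref{pinch}, $X(a(2m_0))\le Cr_0^{\alpha+k+1}$. Integration therefore gives $X(a(m))\le r^{\alpha+k+1}\Lambda(r)^C$. The first assertion follows from \eqref{X}.

For $m=R^k/8$, the set $K_m$ fills one eighth of $\Sigma$, so $\max_{K_m}x_i\ge c/y_i$. Thus $Ry_i\ge\Lambda(R)^{-C}$ for all $i$. Since $k!\prod(Ry_i)=1$, the second assertion follows.
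\end{proof}

\begin{proof}[Proof of Proposition \ref{C0}]
We begin with \eqref{C2}. Let $C_1$ be a large constant. If $r\ge R\Lambda(R)^{-C_1}$, then \eqref{C2} follows from Lemmas \ref{top} and \ref{drift}.

Suppose that $r<R\Lambda(R)^{-C_1}$. By Lemma \ref{drift}, there is $T=r\Lambda(r)^C$ with $K_{2m}\subset\{|x|<T\}$ and $\{|x|\le T\}\subset\Sigma$. By Lemma \ref{pinch}, $u\ge cr^\alpha$ on $\{|x|=T\}$ and $u\ge-Cr^\alpha$ on $\Sigma$. Since $u$ is convex and $u(0)=0$,
$$u(x)\ge B|x|-Cr^\alpha\ \text{ on }\RR_+^k,\qquad B=cr^\alpha/T\in[1,r^{\alpha-1}].$$

Put $W=\{\varphi<B\tau-C'r^\alpha\}$, with $C'$ large. We have $\varphi\ge2B\tau-O^*(r^\alpha)$. This follows from \eqref{H2} at the scale $r^{1+4n\epsilon}$ if that is at most $R$, and otherwise from Lemma \ref{top} and the choice of $C_1$. Hence $W\subset\{\tau\le S\}$ for some $S=O^*(r)$. By (a), $W$ lies in the exceptional set, so $\nu(W)\le\frac12$. Lemma \ref{well} now gives $\varphi\ge B\tau-C'r^\alpha-CS$. As $S\le r^\alpha$, this proves \eqref{C2}.

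We turn to \eqref{C1}. Let $C_2$ be a large constant and put $r_1=r\Lambda(r)^{C_2}$. The constants $C$ below do not depend on $C_2$, because $\Lambda(r_1)\le\Lambda(r)^2$ for $r_*$ large. If $r_1>R$, then \eqref{C1} follows from Lemmas \ref{top} and \ref{drift}. So assume that $r_1\le R$, and put $H=r_1^\alpha$. By \eqref{C2} and (c),
$$\{\hat\varphi<2H\}\subset\{\tau\le T\}\ \text{ with }T=r_1\Lambda(r)^C,\qquad\max_{U_0}\hat\varphi\le\Lambda(r)^Cr^\alpha.$$

Put $\tau'=\log(1+|p|^2)$ and
$$I_j=\int_{\hat\varphi<2H}(2H-\hat\varphi)^j\,\omega^{n-j}\wedge(dd^c\tau')^j.$$
We have $dd^c(2H-\hat\varphi)_+^j\ge-j(2H-\hat\varphi)^{j-1}1_{\{\hat\varphi<2H\}}\,\omega$, and $-CT\le\tau'-CT\le0$ on the domain of integration. As in \cite{Bl}, integration by parts gives $I_j\le CT\,I_{j-1}$. Since $I_0\le\mu\{\tau\le T\}\le CT^k$ and $n\alpha=n+k$, we get
\begin{equation}\label{degree}
\int_{\hat\varphi<H}\omega\wedge(dd^c\tau')^{n-1}\le CT^{n+k-1}H^{1-n}\le\Lambda(r)^CH/r_1.
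\end{equation}

Let $N(s)$ be the maximum of $\hat\varphi$ on $\{\log|p|^2\le s\}$, and define $s_1>0$ by $N(s_1)=H$. It suffices to show that $s_1\ge2c_0r$, since then $\varphi\le\hat\varphi\le H$ on $\{\tau\le r\}$. Suppose not.

Summing $\hat\varphi$ over the fibers of $p$ gives a nonnegative psh function $\Phi$ on $\CC^n$. Let $\bar\Phi(s)$ be its mean on the sphere $\{\log|z|^2=s\}$. By the Lelong-Jensen formula, for $0\le s<s_1$ the derivative $\bar\Phi'(s)$ is at most $C$ times the left side of \eqref{degree}. By the Poisson formula, $N(s_1-2)\le C\bar\Phi(s_1)$. By \eqref{three} and \eqref{H1}, $N(s_1)-N(s_1-2)=O^*(r^{\alpha-1})$. Altogether,
$$H\le\Lambda(r)^C\big(r^\alpha+Hr/r_1\big)\le2\Lambda(r)^{C-C_2}H.$$
This is false for $C_2$ large, and the proposition is proved.
\end{proof}

\section{Existence of complete Calabi-Yau metrics}
Fix $\epsilon$ and $r_*$ as in Proposition \ref{C0}. We first find parameters to which that proposition applies at the fixed scale $r_*$.

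\begin{lem}\label{brouwer}
For every large $R$, there is $y\in\mathcal Y_R$ such that $(y,r_*)$ is balanced and $\epsilon$-controlled.
\end{lem}
\begin{proof}
Let $Q=\RR^k/\RR(1,\dots,1)$. The map $y\mapsto[\log y]$ identifies $\mathcal Y_R$ with a convex body in $Q$ which contains a ball of radius $c\epsilon\log R$ about $0$. Let $\bar x$ be the barycenter of $K_{r_0^k}$, and define
$$\Psi:\mathcal Y_R\times[r_*,R/16]\to Q,\qquad\Psi(y,r_0)=\big[(\log(\bar x_i/\xi_i))_i\big].$$
This map is continuous, since $u$ depends continuously on $y$ and is strictly convex. Its zeros are the balanced pairs.

For $r_0=R/16$, the set $K_{r_0^k}$ fills a definite fraction of $\Sigma$. So $c\le y_i\bar x_i\le1$, and $\Psi(y,R/16)=-[\log y]+O(1)$. Thus $\Psi(\cdot,R/16)$ has degree $\pm1$ at $0$. All its zeros satisfy $\ecc(y)\le C$, so they are $\epsilon$-controlled by Lemma \ref{top}.

Let $\mathcal Z$ be the set of $\epsilon$-controlled zeros of $\Psi$. It is compact. By Proposition \ref{C0}, each of its points is $\epsilon/2$-controlled. In particular $\mathcal Z$ avoids $\partial\mathcal Y_R$. Since $\sup_U|\varphi_{y'}-\varphi_y|/\tau\to0$ as $y'\to y$, every pair close to an $\epsilon/2$-controlled pair is $\epsilon$-controlled. Hence $\mathcal Z$ is open in $\Psi^{-1}(0)$.

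Choose a neighborhood of $\mathcal Z$ whose closure contains no other zero. By homotopy invariance, the Brouwer degree of $\Psi(\cdot,r_0)$ on its slices is independent of $r_0$. It is $\pm1$ at $r_0=R/16$, so $\mathcal Z$ contains a point with $r_0=r_*$. When $k=1$, the space $Q$ is a point and the argument reduces to the connectedness of $[r_*,R/16]$.
\end{proof}

We can now prove Theorem \ref{main}, in a slightly more precise form.

\begin{theo}
There is a smooth function $\varphi\ge0$ on $U$ such that $\omega=dd^c\varphi$ is a complete Calabi-Yau metric,
$$|\partial\varphi|_\omega^2\le(n+2)\varphi,\qquad\Lambda(\tau)^{-C}\tau^\alpha\le\varphi\le\Lambda(\tau)^C\tau^\alpha\ \text{ for $\tau$ large},$$
and geodesic balls with a fixed center have volume $r^{2k/\alpha+o(1)}$ as $r\to\infty$.
\end{theo}
\begin{proof}
Let $R_j\to\infty$, and let $\varphi_j$ be the potentials given by Lemma \ref{brouwer}, with metrics $\omega_j$. They satisfy \eqref{C1} and \eqref{C2} with $r_0=r_*$. So the $\hat\varphi_j$ are locally uniformly bounded, and for each $H$ the sets $\{\hat\varphi_j<H\}$ lie in a fixed compact set. On each compact set, $\omega_j^n=\mu$ for $j$ large. By \eqref{A}, the constants $\kappa_j$ of Lemma \ref{gradient} tend to $0$.

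Put $f={\rm tr}_{\omega_j}\theta=\Delta_{\omega_j}\tau$. Since ${\rm Ric}(\omega_j)\ge0$, the Chern-Lu inequality gives $\Delta_{\omega_j}\log f\ge-Bf$, where $B$ depends only on $\theta$. The function
$$\log f+(B+1)\tau+2\log(H-\hat\varphi_j)$$
attains its maximum on $\{\hat\varphi_j<H\}$. At that point,
$$(H-\hat\varphi_j)^2f\le2nH+2|\partial\varphi_j|_{\omega_j}^2\le C(H),$$
by Lemma \ref{gradient}. Since $\tau$ is bounded on this set, we conclude that $\omega_j\ge c(H)\theta$ on $\{\hat\varphi_j<H/2\}$. The equation then gives an upper bound for $\omega_j$ there. By the Evans-Krylov and Schauder estimates, a subsequence of the $\hat\varphi_j$ converges smoothly on compact sets. The limit $\varphi\ge0$ is strictly psh and satisfies $(dd^c\varphi)^n=\mu$.

Lemma \ref{gradient} passes to the limit and gives the stated gradient bound. The growth bounds follow from \eqref{C1} with $r=\tau$, and from \eqref{C2} with $r=\tau\Lambda(\tau)^{-3C}$. In particular, $\sqrt{1+\varphi}$ is a proper function with bounded gradient. Therefore $\omega$ is complete.

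A ball of large radius $r$ lies in $\{\varphi\le Cr^2\}\subset\{\tau\le r^{2/\alpha+o(1)}\}$. By Lemma \ref{equi}, its volume is at most $r^{2k/\alpha+o(1)}$.

For the lower bound we work in the main chart. Integrating by parts as in \eqref{vertical}, we see that the average of $\sum_{i\le k}|z_i\partial_{z_i}|_\omega^2$ over $\{x\in[T,4T]^k\}$ is at most $T^{\alpha-2+o(1)}$. Consider the paths $s\mapsto(sx_0,\vartheta,z')$, $1\le s\le T$, where $x_0\in[1,2]^k$. They start in a fixed compact set. Summing over dyadic intervals of $s$ shows that their average length is at most $T^{\alpha/2+o(1)}$. At least half of them have length at most twice the average, and the endpoints of these fill a set of measure at least $cT^k$. This gives the lower bound and completes the proof.
\end{proof}

\end{document}
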